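\documentclass{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand\FF{\mathbb F}\newcommand\QQ{\mathbb Q}\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathscr O}\newcommand\cS{\mathscr S}\newcommand\cD{\mathscr D}
\newcommand\cE{\mathscr E}\newcommand\cY{\mathscr Y}\newcommand\cN{\mathscr N}
\renewcommand\H{\operatorname{H}}
\newcommand\pic{\operatorname{Pic}}
\newcommand\trdeg{\operatorname{trdeg}}
\newcommand\perf{\mathrm{perf}}

\begin{document}

\title[The section conjecture in positive characteristic]{The section conjecture in positive characteristic for curves with at least four moduli}
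\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective hyperbolic curve over a finitely generated field $k$ of characteristic $p$, whose field of moduli has transcendence degree at least $4$. We prove Grothendieck's section conjecture for $X$: the conjugacy classes of sections of the \'etale fundamental group are the points of $X$ over the perfect closure of $k$.

Along the way, we show that a non-isotrivial curve has a finite \'etale cover on which no two distinct points differ by torsion, and we prove a Lefschetz theorem for big divisors.
\end{abstract}

\maketitle

\section{Introduction}

Unless we say otherwise, a curve is smooth, projective, geometrically connected and of genus at least $2$.

\subsection{The section conjecture}

Let $X$ be a curve over a field $k$ with absolute Galois group $G_k$. A \emph{Galois section} is a splitting of
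\[1\to\pi_1(X_{\bar k})\to\pi_1(X)\to G_k\to 1,\]
and $\cS_{X/k}$ denotes the set of Galois sections up to conjugation by $\pi_1(X_{\bar k})$. Each rational point gives a section. Grothendieck conjectured \cite{Gro} that $X(k)\to\cS_{X/k}$ is bijective when $k$ is finitely generated over $\QQ$.

Over $p$-adic fields, G. Bresciani proved the analogue of this statement for the toric fundamental group \cite{Bre}, and a proof for the \'etale fundamental group has since been announced \cite{OAI}. Over finitely generated fields, the conjecture is known for particular curves. These include the generic curve of genus $\ge5$, by R. Hain \cite{Hai}, the generic pointed curves of genus $\ge3$, by M. Luo and T. Watanabe \cite{LW}, and, by \cite{OAI}, the curves over number fields whose rational points are cut out by finite descent.

\subsection{Positive characteristic}

Now let $k$ be finitely generated over $\FF_p$. The perfect closure $k^{\perf}$ has the same Galois group as $k$, so purely inseparable points give sections too. Write $\mu(X)$ for the \emph{number of moduli} of $X$, that is, the transcendence degree over $\FF_p$ of the residue field of the point $[X]\in M_g$. A curve defined over a finite field has uncountably many sections, so one has to assume $\mu(X)\ge1$.

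\begin{conjecture}\label{conj}
If $k$ is finitely generated over $\FF_p$ and $\mu(X)\ge1$, then $X(k^{\perf})\to\cS_{X/k}$ is bijective.
\end{conjecture}

The closest earlier result we know is due to Watanabe \cite{Wat}: the generic curve of genus $\ge4$ in characteristic $p$ has no sections.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $k$ be finitely generated over $\FF_p$, and let $X$ be a curve over $k$ with $\mu(X)\ge4$. Then
\[X(k^{\perf})\to\cS_{X/k}\]
is bijective.
\end{theorem}

There is no assumption on $p$, on the monodromy, on the degenerations of $X$, or on Mordell--Weil and Tate--Shafarevich groups. The hypothesis depends only on $X_{\bar k}$, so it persists over every finitely generated extension of $k$.

We do not prove all of Conjecture~\ref{conj}. The cases $1\le\mu(X)\le3$, which include curves over global function fields, are out of reach of our method, and we prove nothing over number fields.

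\subsection{Two byproducts}

Fix a prime $\ell\ne p$. For $m$ prime to $p$, let $X^{[m]}$ be the maximal abelian \'etale cover of $X_{\bar k}$ of exponent $m$. Call a curve \emph{torsion-separated} if the difference of two distinct geometric points is never torsion in the Jacobian.

\begin{theorem}\label{thm:torsion}
There is an integer $n=n(g,p,\ell)$ such that $(X^{[\ell]})^{[\ell^n]}$ is torsion-separated for every curve $X$ of genus $g$ in characteristic $p$ with $\mu(X)\ge1$.
\end{theorem}

Bresciani asks in \cite[\S1]{Bre} whether his theorem on separating points in \'etale covers holds in positive characteristic, and whether the differences can be made non-torsion. Theorem~\ref{thm:torsion} answers both questions for non-isotrivial curves in characteristic $p$.

\begin{theorem}\label{thm:lefschetz}
Let $Z$ be a smooth projective variety of dimension $\ge4$ over $\bar\FF_p$, let $E$ be a big effective divisor, and let $\gamma\in\H^2(Z,\QQ_\ell(1))$. If $\gamma$ vanishes on a dense open subset of each component of $E$, then it vanishes on a dense open subset of $Z$. Equivalently, it is a $\QQ_\ell$-linear combination of divisor classes.
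\end{theorem}

\subsection{Strategy and sources}

Spread $X$ out over a variety $S$, and suppose that $\dim S=\mu(X)$. A section has a class $c$ in the cohomology of the Tate module, and the main task is to show that $c$ is the class of a point of $X$.

An \'etale $\ZZ/p$-cover degenerates along a divisor where a Hasse invariant vanishes, and its stable reduction acquires nodes. Where two such divisors cross, we combine the two degenerations and obtain a node which \emph{moves} along an exceptional divisor. This forces $c$ to be the class of a point along the crossing (\S\ref{sect:punctures}). There are enough crossings (\S\ref{sect:hasse}) to go up twice using Theorem~\ref{thm:lefschetz}: first to the Hasse divisors, and then to $S$ (\S\ref{sect:ascent}, \S\ref{sect:proof}). Each step needs a base of dimension $\ge3$, which explains the number $4$.

Several ingredients are borrowed. Nodes were produced from $p$-covers by M. Raynaud \cite{Ray90} and A. Tamagawa \cite{TamRNS}. The localization of sections on a stable model is due to F. Pop and J. Stix \cite{PSt}, and we use the version of Y. Hoshi and S. Mochizuki \cite{HM}. Lemma~\ref{lem:moving} is a variant of Bresciani's theorem on $t$-birational sections \cite{Bre24}. Section~\ref{sect:hasse} adapts the method of Pop--Sa\"idi \cite{PSa} and Tamagawa \cite{TamFin}. Theorem~\ref{thm:lefschetz} combines the Grothendieck--Lefschetz theorem up to $p$-torsion, as in \cite{BdJ}, with gluing of line bundles over $\bar\FF_p$, as in \cite{Kee}.

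\subsection{Notation and conventions}

A \emph{base} is a connected, smooth, separated $\FF_p$-scheme of finite type. If $X\to S$ is a family of curves, $J$ is its Jacobian, $V$ is the rational $\ell$-adic Tate module of $J$, and
\[j\colon X\to J,\qquad j(x)=(2g-2)x-K_X.\]
For $t\in S$, a subscript $t$ denotes restriction to the residue field $\kappa(t)$. For an integral subscheme $D\subset S$, a subscript $D$ refers to its generic point. Cohomology with $\ell$-adic coefficients is continuous \'etale cohomology. We freely use alterations \cite{dJ} and the theory of weights \cite{Del}.

\section{Sections and their classes}

Let $U\to S$ be a family of curves over a connected scheme, or the complement of a section in such a family. Let $\Delta_U$ be the pro-$\ell$ fundamental group of a geometric fibre. There is a corresponding quotient $\Pi_U$ of $\pi_1(U)$ and an exact sequence
\[1\to\Delta_U\to\Pi_U\to\pi_1(S)\to1,\]
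compatible with base change \cite[\S2]{Sti}. Its splittings are called \emph{pro-$\ell$ sections}. If $\sigma$ is a pro-$\ell$ section of $X\to S$, the difference between $j\circ\sigma$ and the zero section is a class $c(\sigma)\in\H^1(S,V)$. For a point $x$, the class $c(x)$ is the Kummer class of $j(x)$.

Over a finitely generated field $\kappa$, the restriction maps on $\H^1(-,V)$ to finitely generated extensions are injective. The Mordell--Weil theorem gives an inclusion
\[J(\bar\kappa)\otimes\QQ_\ell\subset\varinjlim_{\kappa'/\kappa\text{ finite}}\H^1(\kappa',V).\]

\begin{definition}
A class $c\in\H^1(\kappa,V)$ is \emph{algebraic} if it lies in $J(\bar\kappa)\otimes\QQ_\ell$. It is \emph{geometric} if $c=c(x)$ for some $x\in X(\bar\kappa)$.
\end{definition}

If $X$ is torsion-separated, the point $x$ is unique. It is then Galois invariant, so it belongs to $X(\kappa^{\perf})$.

The following weight argument is due to H. Nakamura \cite{Nak}.

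\begin{lemma}\label{lem:weights}
Let $U$ be a curve, or a curve minus a rational point, over a finitely generated field $\kappa$. Let $G\subset\Pi_U$ be a closed subgroup surjecting onto $G_\kappa$, such that $I=G\cap\Delta_U$ is a quotient of $\ZZ_\ell(1)$ as a $G$-module. If $I\ne1$, then $U$ is not proper and $G$ lies in a decomposition group of the cusp.
\end{lemma}

\begin{proof}
Let $N\subset\Delta_U$ be an open characteristic subgroup. The group $GN$ defines a cover $U'\to U$ over $\kappa$ with $\Delta_{U'}=IN$. By weights, $I$ maps trivially to the Tate module of the Jacobian of the compactification of $U'$. So the cyclic $\ell$-group $IN/N$ is generated by cuspidal inertia groups, and hence by one of them. Thus $I$ fixes a cusp of the cover defined by $N$.

In the limit, $I$ fixes a cusp of the universal pro-$\ell$ cover. This cusp is unique, because the inertia groups of distinct cusps intersect trivially. Since $G$ normalizes $I$, it fixes the same cusp.
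\end{proof}

We will use the fact that the absolute Galois group of a henselian valued field splits over that of its residue field \cite{KPR}.

\begin{lemma}\label{lem:spread}
Let $X\to S$ be a family of curves over a base, and $s$ a Galois section of the generic fibre. The pro-$\ell$ section induced by $s$ extends to a pro-$\ell$ section $\sigma$ of $X\to S$. For each prime divisor $D\subset S$, the section $\sigma_D$ is induced by a Galois section of $X_D$.
\end{lemma}

\begin{proof}
Restricting $s$ to a decomposition group at $D$ and specializing, we get a homomorphism to $\pi_1(X_D)$ over $G_{\kappa(D)}$. Apply Lemma~\ref{lem:weights} to its image in $\Pi_{X_D}$. It shows that the inertia group at $D$ maps trivially. Purity of the branch locus gives $\sigma$, and a splitting of the decomposition group gives the second assertion.
\end{proof}

In this situation, we call $c(\sigma)\in\H^1(S,V)$ the \emph{class of $s$}.

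\section{Torsion differences}

In this section we prove Theorem~\ref{thm:torsion}. The height of a difference of two points is a positive term minus contributions from the singular fibres. We show that these contributions become negligible in abelian covers.

The \emph{reduction graph} of a stable curve over a discrete valuation ring is its dual graph, where the length of an edge is the thickness of the node. For a complex divisor $\nu$ of degree $0$ on a metric graph, set
\[\|\nu\|^2=\min\Bigl\{\sum_e\operatorname{length}(e)\,|i_e|^2 : \partial i=\nu\Bigr\},\]
where $i$ runs over the $1$-chains of a subdivision containing the support of $\nu$. This is a Hermitian norm, and $\|y-y'\|^2$ is the effective resistance between $y$ and $y'$.

\begin{lemma}\label{lem:resistance}
Let $M$ be a power of $\ell$. Let $X$ be a curve of genus $g$ over a discretely valued field with algebraically closed residue field of characteristic $p$. Assume that $Y=X^{[M]}$ and its deck transformations are defined over this field, and that $X$ and $Y$ have stable reduction. If the reduction graph $\Gamma$ of $X$ has total length $\delta$ and no separating edges, then
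\[\|y-y'\|^2\le C_g\,\delta\,M^{-1/2}\]
for all points $y,y'$ of the reduction graph $\Gamma_Y$ of $Y$. Here $C_g$ depends only on $g$.
\end{lemma}

\begin{proof}
Let $Q=(\ZZ/M)^{2g}$, so that $\Gamma=\Gamma_Y/Q$. The stabilizer of an edge is generated by its vanishing cycle, which has order $M$. An edge of $\Gamma$ of length $\lambda$ therefore has $|Q|/M$ preimages, each of length $\lambda/M$.

Let $e_\chi$ be the projector attached to a character $\chi$ of $Q$. It sends one such preimage to a chain of squared norm $\lambda/|Q|$ if $\chi$ is trivial on the stabilizer, and to $0$ otherwise. Call $\chi$ \emph{special} if it is trivial on some edge stabilizer. There are at most $(3g-3)M^{2g-1}$ special characters.

Subdivide $\Gamma$ at the image of $y$, and lift a spanning tree through $y$. The group $Q$ is generated by the stabilizers of the vertices of this lift and by one element for each edge outside the tree. Extract a basis $\gamma_1,\dots,\gamma_{2g}$ from these generators. Then $y$ is joined to $\gamma_iy$ by a path which covers each edge of $\Gamma$ at most twice. Hence
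\[|1-\chi(\gamma_i)|^2\,\|e_\chi y\|^2\le4\delta/|Q|\]
for $\chi\ne1$, and the left side is $0$ unless $\chi$ is special.

Write $\chi(\gamma_i)=\exp(2\pi\sqrt{-1}\,a_i/M)$ with $|a_i|\le M/2$, and let $|a|=\max_i|a_i|$. We obtain
\[\|e_\chi y\|^2\le\delta\,M^{2-2g}\,|a|^{-2}.\]
The sum of these bounds over $0<|a|\le M^{3/4}$ is $O_g(\delta M^{-1/2})$, because $g\ge2$. The same holds for the sum over the special characters with $|a|>M^{3/4}$. These estimates also apply to $y'$. Finally, $\|e_1(y-y')\|^2\le\delta/|Q|$. The lemma follows by orthogonality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Put $X_1=X^{[\ell]}$, of genus $g_1$, and $Y=X_1^{[M]}$ with $M=\ell^n$.

The reduction graphs of $X_1$ have no separating edges. Indeed, an edge above a non-separating edge lies on a lift of a multiple of a cycle. The edges above a separating edge join the connected components above its two sides in a complete bipartite graph, with at least two vertices on each side.

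Suppose that $y\ne y'$ are geometric points of $Y$ with torsion difference. Since $\mu(X)\ge1$, we can define everything over the function field of a smooth projective one-dimensional variety $C$ over an algebraically closed field, in such a way that $X_1$ is not isotrivial over $C$. We may assume that $X_1$ and $Y$ have semistable reduction. On the minimal regular model of $Y$, the vanishing of the N\'eron--Tate height of $y-y'$ reads
\[\sum_{v\in C}\|y-y'\|_v^2=-(y-y')^2\ge\omega_Y\cdot y+\omega_Y\cdot y'.\]
Here $\omega_Y$ is the relative dualizing sheaf, and the inequality follows from adjunction.

The map of stable models is an admissible cover. So $\omega_Y\cdot y=\omega\cdot x$, where $x$ is the image of $y$ and $\omega$ is the relative dualizing sheaf of $X_1$. The Hodge index theorem, applied to $\omega-(2g_1-2)x$, gives $\omega^2\le4g_1(g_1-1)\,\omega\cdot x$. The same holds for $y'$. By Lemma~\ref{lem:resistance},
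\[\frac{\omega^2}{2g_1(g_1-1)}\le C_{g_1}M^{-1/2}\sum_v\delta_v.\]
The class $\kappa_1$ is ample on $\overline M_{g_1}$ \cite{Cor}. Therefore $\omega^2>0$, and $\omega^2\ge\epsilon\sum_v\delta_v$ for some $\epsilon>0$ depending only on $g_1$ and $p$. This bounds $M$.
\end{proof}

\section{Hasse divisors}\label{sect:hasse}

Let $f\colon X\to S$ be a family of curves over a base. Consider a Galois \'etale cover $Y\to X$ with geometrically connected fibres over $S$, whose group $Q$ has order prime to $p$. An irreducible $\FF_p[Q]$-module defines a local system $N$ on $X$. We call these local systems \emph{simple}. The sheaf
\[M(N)=R^1f_*(N\otimes_{\FF_p}\cO_X)\]
is a direct summand of the relative $\H^1$ of $\cO_Y$. It is a vector bundle, compatible with base change, and it carries a semilinear Frobenius $F$.

Let $h(N)\subset S$ be the locus where the linearization of $F$ is not invertible. It is either $S$ or a divisor, possibly empty. We say that $N$ is \emph{ordinary} at the points outside $h(N)$.

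\begin{definition}
A prime divisor of $S$ is a \emph{Hasse divisor} if it is the closure of the image of a component of $h(N)\subsetneq S'$, for some connected \'etale $S'\to S$ and some simple local system $N$ on $X_{S'}$.
\end{definition}

The purpose of this section is to produce many Hasse divisors.

\begin{proposition}\label{prop:hasse}
Assume that $S\to M_g$ is quasi-finite, and let $C\subset S$ be an integral locally closed subscheme of dimension $1$. There are a connected \'etale $S'\to S$, a component $C'$ of the preimage of $C$, and a simple local system $N$ on $X_{S'}$ such that $h(N)$ meets $C'$ and does not contain it.
\end{proposition}

It matters for us that $N$ is ordinary at the generic point of $C'$, and not only that its $p$-rank drops. We deduce this from the following three results. Call an abelian variety \emph{constant} if it is geometrically isogenous to one defined over $\bar\FF_p$.

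\begin{enumerate}
\item[(A)] (Sa\"idi--Tamagawa \cite[Theorem 3.10]{ST}.) After a finite \'etale base change, a non-isotrivial family of curves has a finite \'etale cover, with Galois closure of degree prime to $p$, whose fibres do not all have the same $p$-rank.
\item[(B)] (Raynaud \cite[\S4]{Ray82}.) The Jacobian of a family of curves $Y$ carries a relative effective divisor $\Theta$, numerically $p(p-1)$ times the principal polarization, with the following property. A line bundle $L\ne\cO$ of order prime to $p$ lies on $\Theta$ if and only if $F\colon\H^1(Y,L)\to\H^1(Y,L^p)$ is not bijective. This $\Theta$ is the pullback of Raynaud's divisor by the relative Frobenius.
\item[(C)] (Pink--Roessler \cite[\S3]{PR}.) Let $Z$ be an irreducible subvariety of an abelian variety $A$ over an algebraically closed field of characteristic $p$, and let $B$ be its reduced connected stabilizer. If torsion points are dense in $Z$, then $Z-Z$ generates a constant abelian subvariety of $A/B$.
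\end{enumerate}

The next two lemmas are well known, see \cite{AI} and \cite[\S2]{TamFin}.

\begin{lemma}\label{lem:primetop}
Let $A\ne0$ be an abelian variety over $\bar\FF_p$, and $Z\subset A$ an irreducible subvariety such that $Z-Z$ generates $A$. Then $Z$ contains infinitely many points of order prime to $p$.
\end{lemma}

\begin{proof}
The fundamental group of the normalization of $Z$ has open image in $\pi_1(A)$. So the number of components of $[p^m]^{-1}Z$ is eventually constant in $m$, and all these components are defined over one finite field $\FF_q$. Choose $p^m$ killing $A(\FF_q)[p^\infty]$. For every large prime $r$ we have $A(\FF_{q^r})[p^\infty]=A(\FF_q)[p^\infty]$. Hence the $\FF_{q^r}$-points of $[p^m]^{-1}Z$ map to points of $Z$ of order prime to $p$. Their number is unbounded by the Lang--Weil estimate.
\end{proof}

\begin{lemma}\label{lem:gonality}
Let $Y$ be a curve over an algebraically closed field of characteristic $p$. For every large prime $r$, no component of the divisor $\Theta$ of $Y^{[r]}$ is a translate of an abelian subvariety.
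\end{lemma}

\begin{proof}
Suppose that a translate of $B\subset J$ is a component, and let $m$ be the degree of $Y^{[r]}\to J/B$. The elliptic curve complementary to $B$ has degree $m$ for the principal polarization, and its intersection number with $B$ is $m^2$. Since $\Theta-B$ is nef, $m\le p(p-1)$.

Let $K$ be the compositum of the conjugates of the function field of $J/B$ under $Q=(\ZZ/r)^{2g}$. It has index at most $m$ in the function field of $Y^{[r]}$, and it is generated by at most $m$ conjugates. By Castelnuovo's inequality, its genus is bounded in terms of $p$. For $r>m$, the group $Q$ acts faithfully on $K$. Since $2g\ge4$, this is impossible for large $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hasse}]
We may assume that $C$ is smooth. It suffices to find a point $b\in C(\bar\FF_p)$ and a simple local system on $X_b$ which is not ordinary, but whose deformation along $C$ is generically ordinary. Indeed, such a local system extends over an \'etale neighbourhood of $b$ in $S$. For this purpose we may work over $\bar\FF_p$, and replace $C$ by open subsets and finite covers.

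By (A) and Lemma~\ref{lem:gonality}, there is a cover $Y\to X|_C$, with Galois closure of degree prime to $p$, whose geometric generic fibre has two properties. Its Jacobian $J$ contains a simple non-constant abelian subvariety $P$, and no component of $\Theta\subset J$ is a translate of an abelian subvariety.

Call $a\in J$ \emph{good} if it has prime order different from $p$ and none of its non-zero multiples lies on $\Theta$. A fixed divisor contains $O(r^{2\dim J-2})$ points of $J[r]$, so good points are Zariski dense. We claim that, for some good $a$, there are torsion points $L\in a+P$ of arbitrarily large order prime to $p$ which specialize into $\Theta_b$ for some $b\in C$.

If $\dim P\ge2$, take any good $a$. A component of $(\Theta-a)\cap P$ is an ample divisor of $P$, because $P$ is simple. For general $b$ it specializes to an irreducible ample divisor, whose differences generate $P_b$. The claim follows from Lemma~\ref{lem:primetop}.

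If $\dim P=1$, choose a component $\Theta_1$ of $\Theta$ which is not stable under $P$. It is generically finite over $J/P$. It is not a translate of an abelian subvariety, so $\Theta_1-\Theta_1$ generates $J$. By (C), its torsion points are not dense. Hence there are a good $a$ and a non-torsion $\gamma\in P$ with $a+\gamma\in\Theta$. Replace $C$ so that $\gamma$ is a section disjoint from the zero section. As $r\ne p$ runs over the primes, the intersection number of $r\gamma$ with the zero section over the compactification of $C$ grows like $r^2$. The contribution of each point outside $C$ stays bounded, since $r$ is invertible on the formal group. So, for large $r$, the point $\gamma_b$ has order $r$ for some $b\in C$. This proves the claim.

By (C), each of the finitely many proper closed subsets $\Theta\cap(p^ia+P)$ of $p^ia+P$ contains only finitely many torsion points. Take $L$ as in the claim, of large enough order. Then no $p^iL$ lies on $\Theta$ in the generic fibre, whereas $L_b\in\Theta_b$.

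The direct sum of the distinct line bundles $L^{p^i}$ is $N'\otimes\cO_Y$ for an $\FF_p$-local system $N'$. By (B), Frobenius is bijective on its cohomology generically, but not at $b$. The pushforward of $N'$ to $X$ has monodromy of order prime to $p$, and one of its irreducible summands has the required property.
\end{proof}

\section{Moving punctures}\label{sect:punctures}

We now show that the class of a section is geometric where two Hasse divisors cross. This is the only step that uses covers of degree divisible by $p$.

\begin{proposition}\label{prop:crossing}
Let $X\to S$ be a family of curves over a base, and let $c$ be the class of a Galois section of the generic fibre. Let $N_1,N_2$ be simple local systems, and let $H_1,H_2$ be prime divisors with
\[H_1\subset h(N_1),\quad H_1\not\subset h(N_2),\quad H_2\subset h(N_2),\quad H_2\not\subset h(N_1).\]
Then $c_W$ is geometric for every component $W$ of $H_1\cap H_2$.
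\end{proposition}

\subsection{Lifting to the complement of a transcendental point}

\begin{lemma}\label{lem:moving}
Let $\sigma$ be a pro-$\ell$ section of a curve $X$ over a finitely generated field $\kappa$. Let $\kappa'/\kappa$ be finitely generated of transcendence degree $1$, and let $z\in X(\kappa')$ be a point which is not algebraic over $\kappa$. If $\sigma_{\kappa'}$ lifts to a pro-$\ell$ section of $X_{\kappa'}\smallsetminus\{z\}$, then $c(\sigma)$ is geometric.
\end{lemma}

\begin{proof}
After finite extensions, $\kappa'$ is the function field of a curve $T$ over $\kappa$, and $z\colon T\to X$ is a finite morphism. Let $U\subset X\times T$ be the complement of its graph, viewed as a family over $T$. The lift is a homomorphism $\rho\colon G_{\kappa'}\to\Pi_U$.

Suppose that $\rho$ factors through $\pi_1(T)$, and pass to $\bar\kappa$. Choose $m$ with $\ell^m\nmid\deg z$. By the K\"unneth formula, the class of the graph in $\H^2(X\times T,\ZZ/\ell^m(1))$ comes from the group $\Delta_X\times\Delta_T$. This class vanishes on $U$. It therefore vanishes on the pro-$\ell$ fundamental group of $U$, whose $\H^2$ injects into that of $U$. So its pullback by $\rho$ is zero. On the other hand, $\rho$ lifts the map $\gamma\mapsto(1,\gamma)$ to $\Delta_X\times\Delta_T$, so the pullback has degree $\deg z$. This is a contradiction.

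Hence $\rho$ is ramified at some closed point $t\in T$. Apply Lemma~\ref{lem:weights} to the image in $\Pi_{U_t}$ of a decomposition group at $t$. It shows that $\sigma_{\kappa(t)}$ is the section of the point $z(t)$.
\end{proof}

\subsection{Degenerate Artin--Schreier covers}

Let $Y$ be a curve over an algebraically closed field of characteristic $p$. If a cocycle $(e_{ij})$ represents a class $e\in\H^1(Y,\cO)$ with $Fe=0$, write $e_{ij}^p=f_i-f_j$ and set $\omega(e)=df_i$. The map $e\mapsto\omega(e)$ is the usual semilinear bijection from $\ker F$ to the space of locally exact regular differentials. It commutes with extension of the ground field.

\begin{lemma}\label{lem:degenerate}
Let $R$ be a complete discrete valuation ring of characteristic $p$ with fraction field $K$, and let $Y$ be a family of curves over $R$. Let $\alpha\in\H^1(Y_K,\cO)$ be fixed by $F$. Assume that $\alpha=e/\pi$, where $\pi$ lies in the maximal ideal and $e\in\H^1(Y,\cO)$ has non-zero reduction $\bar e$.

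Then $F\bar e=0$, and there is a geometrically connected \'etale $\ZZ/p$-cover of $Y_K$ such that the normalization of $Y$ in this cover is not smooth above the zeros of $\omega(\bar e)$. This remains true after every finite extension of $K$.
\end{lemma}

\begin{proof}
We have $Fe=\pi^{p-1}e$. So $e$ comes from a torsor under the kernel of $t\mapsto t^p-\pi^{p-1}t$ on $\mathbb G_a$. This torsor has local equations $t^p-\pi^{p-1}t=f_i$, and its generic fibre is a geometrically non-trivial $\ZZ/p$-cover. Its special fibre $t^p=\bar f_i$ is smooth exactly where $\omega(\bar e)=d\bar f_i$ does not vanish. The torsor is Cohen--Macaulay and smooth outside finitely many closed points. It is therefore normal, also after extending $K$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:crossing}}

We use the following case of the combinatorial section conjecture of Hoshi and Mochizuki.

\begin{theorem}[{\cite[Theorem 1.13(i)]{HM}}]\label{thm:HM}
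Let $Y$ be a curve with stable reduction over a complete discretely valued field $K$ of residue characteristic different from $\ell$. Assume that the $\ell$-adic cyclotomic character of $K$ has open image. Then the image of every pro-$\ell$ section of $Y$ stabilizes a vertex or an edge of the dual graph of the universal pro-$\ell$ cover.
\end{theorem}

Write $s$ for the given Galois section, $\sigma$ for its pro-$\ell$ extension to $S$, and $\kappa=\kappa(W)$.

\emph{Step 1: a class whose reduction moves.}
After an \'etale base change, $N_1$ and $N_2$ come from the same cover $Y'\to X$, with group $Q$. They are not isomorphic, so $N_1\oplus N_2$ is a direct summand of $\FF_p[Q]$. Thus $M=M(N_1)\oplus M(N_2)$ is a direct summand of the relative $\H^1$ of $\cO_{Y'}$.

The scheme of $F$-fixed vectors of $M(N_i)$ is affine and \'etale over $S$. A geometric fibre has $p^{\operatorname{rk}M(N_i)}$ points exactly when it lies outside $h(N_i)$. Let $S'$ be the normalization of $S$ in a finite extension over which all the generic fixed vectors are defined. These vectors are all regular along a prime divisor of $S'$ if and only if the divisor does not lie above $h(N_i)$.

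Choose a point $W'\in S'$ above the generic point of $W$. By going down, there are prime divisors $H_i'\ni W'$ above $H_i$. Choose a fixed vector $\alpha_i$ of $M(N_i)$ with a pole along $H_i'$. It is regular along the other divisor.

The vector $\alpha=\alpha_1+\alpha_2$ defines a rational map from $S'$ to the bundle $\PP(M)$ of lines in $M$. It sends the generic point of $H_i'$ into $\PP(M(N_i))$. These two subbundles are disjoint, so the map is not defined at $W'$. By Zariski's main theorem, the normalization of its graph contains a divisor above $W'$ on which the line spanned by $\alpha$ is not constant.

Let $R$ be the completed local ring of this divisor, with fraction field $K$ and residue field $\kappa'$. Then $\kappa'/\kappa$ is finitely generated of transcendence degree $1$. Write $\alpha=e/\pi$ with $\bar e\ne0$. The line spanned by $\bar e$ is not defined over $\bar\kappa$. In particular $\alpha$ is not integral, since an integral non-zero fixed vector reduces to a non-zero fixed vector, and those are defined over $\bar\kappa$.

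It follows that the divisor of $\omega(\bar e)$ is not defined over $\bar\kappa$. So $\omega(\bar e)$ has a zero whose image $z\in X_W(\overline{\kappa'})$ is not algebraic over $\kappa$.

\emph{Step 2: nodes above $z$.}
Let $Y\to X_K$ be a geometric Galois closure of the cover of $Y'_K$ given by Lemma~\ref{lem:degenerate}. After a finite extension of $K$, we may assume that the deck transformations are defined over $K$, that $s$ lifts to $Y$, and that $z$ is $\kappa'$-rational. We may also assume that $Y$ has a stable model $\cY$ whose components, nodes and branches are rational. The cover extends to a morphism $\cY\to X_R$ \cite[Proposition 4.4]{LL}, which factors through the normalization $\cN$ of $X_R$ in $Y$.

Let $Y_0$ be a component of the special fibre of $\cY$ which dominates $X_{\kappa'}$. We claim that each point of $Y_0$ above $z$ is a node of $\cY$. Such a point is otherwise a smooth point, isolated in its fibre over $\cN$. Then $\cY\to\cN$ is an isomorphism near it, so $\cN$ is smooth at one point above $z$. By the Galois action, $\cN$ is smooth at all points above $z$. A quotient of a smooth relative curve by a finite group is smooth \cite[Notes on Chapters 8 and 10]{KM}, so this contradicts Lemma~\ref{lem:degenerate}.

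\emph{Step 3: localization.}
By Theorem~\ref{thm:HM}, the pro-$\ell$ section of $Y$ induced by $s$ stabilizes a vertex or an edge. In the second case it stabilizes the endpoints, because the branches are rational. Let $Y_0$ be the component below a stable vertex, and let $Y_0^\circ$ be the complement of the nodes in $Y_0$.

The pro-component attached to this vertex is a universal pro-$\ell$ cover of $Y_0^\circ$. The action of $G_K$ on it gives a homomorphism $G_K\to\Pi_{Y_0^\circ}$ over $G_{\kappa'}$. Composing with a splitting $G_{\kappa'}\to G_K$, we get a pro-$\ell$ section of $Y_0^\circ$ whose image in $X_{\kappa'}$ is $\sigma_{\kappa'}$.

If $Y_0$ dominates $X_{\kappa'}$, then $Y_0^\circ$ maps to $X_{\kappa'}\smallsetminus\{z\}$ by Step 2, and Lemma~\ref{lem:moving} applies. Otherwise $Y_0$ is contracted to a point $z'$, and $\sigma_{\kappa'}$ is the section of $z'$. If $z'$ is algebraic over $\kappa$, we are done. If not, a tangential section at $z'$ lifts $\sigma_{\kappa'}$ to $X_{\kappa'}\smallsetminus\{z'\}$, and Lemma~\ref{lem:moving} applies again. \qed

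\section{A Lefschetz theorem for big divisors}

In this section we prove Theorem~\ref{thm:lefschetz}. All schemes are over $\bar\FF_p$, and $n=\dim Z\ge4$.

\subsection{Making the divisor ample}

By Kodaira's lemma, a multiple of $E$ is the sum of an ample divisor and an effective one. Cancelling common components, we may replace $E$ by an effective divisor with smaller or equal support such that $A=\cO(E-E')$ is ample, where $E'$ is effective and has no component in common with $E$. Let $e,e'$ be the equations of $E,E'$.

On $P=\operatorname{Proj}\operatorname{Sym}(\cO\oplus A)$ there are tautological sections $v$ of $\cO(1)$ and $u$ of $\cO(1)\otimes A^{-1}$. The hypersurface $Z'=\{eu=e'v\}$ is the blow-up of $Z$ along $E\cap E'$. It is integral and a local complete intersection. Its Cartier divisor $\{v=0\}$ maps isomorphically to $E$, and has normal bundle $A|_E$.

Since $A$ is ample, the divisor $\{u=0\}\subset P$ can be contracted to the vertex of a projective cone, on which $\{v=0\}$ is ample. Let $Z^*$ be the image of $Z'$ in this cone. After a finite modification at the vertex, we may assume that $Z^*$ has depth $\ge2$ at all closed points. Now $E$ is an ample Cartier divisor of $Z^*$, and a neighbourhood of $E$ in $Z^*$ is open in $Z'$.

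\subsection{Line bundles on the divisor}

\begin{lemma}\label{lem:glue}
The class $\gamma|_E$ lies in the image of $\pic(E)\otimes\QQ_\ell$.
\end{lemma}

\begin{proof}
Choose a proper hypercover $E_\bullet\to E$ by smooth projective schemes, with $E_0$ a disjoint union of alterations of the components. The class $\gamma|_{E_0}$ vanishes on a dense open subset, so it is the class of some $L_0\in\pic(E_0)\otimes\QQ_\ell$. Over $\bar\FF_p$, the groups $\pic^0(E_i)$ are torsion. Hence $\pic(E_i)\otimes\QQ_\ell$ injects into cohomology, and the two pullbacks of $L_0$ to $E_1$ agree.

Line bundles on perfect schemes satisfy descent for the $h$-topology, and passing to the perfection inverts $p$ in the Picard group \cite[Lemma 3.5, Theorem 4.1]{BS}. The obstruction to descending a line bundle on $E_0$ whose two pullbacks agree therefore lies in a subquotient of $\cO(E_2)^\times$. This group is torsion, so $L_0$ comes from some $L\in\pic(E)\otimes\QQ_\ell$.

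The class $\gamma|_E-c_1(L)$ lies in the weight $0$ part of $\H^2(E,\QQ_\ell(1))$. It also lies in the kernel of the restriction to $E_0$, which has negative weights. So it is zero.
\end{proof}

\subsection{End of the proof}

Write $\gamma|_E=\sum a_ic_1(L_i)$. The obstructions to extending $L_i$ to the successive infinitesimal neighbourhoods of $E$ in $Z^*$ lie in the groups $\H^2(E,A^{-m})$, $m\ge1$. These groups are killed by $p$. They vanish for large $m$ by Serre duality, because $E$ is Cohen--Macaulay of dimension $\ge3$. After replacing each $L_i$ by a power, it therefore extends to the formal completion of $Z^*$ along $E$.

The variety $Z^*$ has depth $\ge2$ at its closed points, and depth $\ge3$ at those of the ample divisor $E$. By \cite[Expos\'e XII, Corollaire 3.4]{SGA2}, line bundles on the formal completion extend to an open neighbourhood of $E$. So the $L_i$ extend to a neighbourhood $\iota\colon\Omega\hookrightarrow Z^*$, which we may take to be open in $Z'$.

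Since $\Omega$ is a local complete intersection, $\QQ_\ell[n]$ is perverse on $\Omega$. Thus $R\iota_*\QQ_\ell[n]$ lies in non-negative perverse degrees. Artin vanishing on the affine variety $Z^*\smallsetminus E$ \cite[\S4.1]{BBD} gives
\[\H^2_c(Z^*\smallsetminus E,R\iota_*\QQ_\ell)=0,\]
so $\H^2(\Omega,\QQ_\ell)\to\H^2(E,\QQ_\ell)$ is injective. We conclude that $\gamma|_\Omega=\sum a_ic_1(L_i)$. This class vanishes on a dense open subset of $\Omega$, and $\Omega$ is birational to $Z$. \qed

\section{From divisors to the generic point}\label{sect:ascent}

\begin{definition}
A set $\cD$ of prime divisors of a base $S$ is \emph{abundant} if the following holds for every integral locally closed $C\subset S$ of dimension $1$. There are $D\in\cD$, an \'etale morphism $S'\to S$, and irreducible components $C',D'$ of the preimages of $C,D$ such that $D'$ meets $C'$ and does not contain it.
\end{definition}

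Abundance is inherited by open subsets, finite \'etale covers, universal homeomorphisms and the base change to $\bar\FF_p$, if we take all components of the preimages. So we may replace the function field of $S$ by a finite extension, at the cost of shrinking $S$.

\begin{proposition}\label{prop:ascent}
Let $X\to S$ be a family of curves over a base of dimension $d\ge3$. Assume that $X_t$ is torsion-separated for all points $t$ of codimension $\le2$. Let $c\in\H^1(S,V)$, and suppose that $c_D$ is geometric for all $D$ in an abundant set $\cD$. Then $c$ is geometric at the generic point of $S$.
\end{proposition}

We first show that $c$ is algebraic, and then that it comes from the curve.

\subsection{The class is algebraic}

After replacing $S$, we may assume the following. The family has a section $o$. There is a regular function $u$ on $X\smallsetminus o$ which is non-constant on the generic fibre. There is a finite surjection $Z^\circ\to X$, where $Z^\circ$ is open in a smooth projective variety $Z$. All these varieties are geometrically integral over the same finite field $\FF_q$.

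The section $o$ splits the Leray spectral sequence. It identifies $\H^1(S,V)$ with the space of classes in $\H^2(X,\QQ_\ell(1))$ which vanish on $o$ and on the geometric fibres. Up to sign, Kummer classes correspond to Chern classes of degree $0$ line bundles rigidified along $o$. Let $\gamma$ correspond to $c$.

For $D\in\cD$, the class $\gamma$ becomes a Chern class on $X|_D$ after a generically finite base change. By a trace argument, it vanishes on a dense open subset of $X|_D$.

Now pass to $\bar\FF_p$. The pullback of $\gamma$ to $Z^\circ$ is fixed by Frobenius. It extends to $Z$, because $\H^3_{Z\smallsetminus Z^\circ}(Z,\QQ_\ell(1))$ has positive weights. Let $\cE$ be the set of closures in $Z$ of the components of the preimages of $o$ and of the $X|_D$, $D\in\cD$. The extended class vanishes on a dense open subset of each member of $\cE$.

\begin{lemma}
Some finite sum of members of $\cE$ is big.
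\end{lemma}

\begin{proof}
Since $Z^\circ\to S$ is proper, the prime divisors in $Z\smallsetminus Z^\circ$ induce non-trivial valuations $v_1,\dots,v_r$ of $\bar\FF_p(S)$. Let $\Lambda$ be the group of functions on $S$ with divisor supported on $\cD$ which are units at every $v_i$. Their divisors on $Z$ are supported on $\cE$.

The space $\pic(S)\otimes\QQ$ is a subquotient of $\pic(Z)\otimes\QQ$, so it is finite dimensional. Hence the divisors of elements of $\Lambda$ have finite corank in the free abelian group on $\cD$. So there is a finite set $\cD_0\subset\cD$ such that every $D\in\cD\smallsetminus\cD_0$ appears in the divisor of an element of $\Lambda$.

We claim that $\Lambda$ contains $d$ algebraically independent functions $f_1,\dots,f_d$. If not, a maximal independent subset defines a dominant map $\varphi\colon S^\circ\to\mathbb A^e$, where $e<d$ and $S^\circ\subset S$ is open and disjoint from the members of $\cD_0$. No member of $\cD$ dominates $\mathbb A^e$, because its valuation is non-trivial on a function which is algebraic over $\bar\FF_p(\mathbb A^e)$.

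After base change by a power of the Frobenius of $\mathbb A^e$, reduction and shrinking, $\varphi$ is smooth. A prime divisor which does not dominate $\mathbb A^e$ is then a union of connected components of fibres, as one sees by pulling back to the normalization of its image. The same holds on every \'etale $S^\circ$-scheme. Any one-dimensional $C$ inside a fibre of $\varphi$ now contradicts abundance. This proves the claim.

The residues of $f_1,\dots,f_d$ at each $v_i$ are algebraically dependent. So some non-zero $h\in\bar\FF_p[f_1,\dots,f_d]$ has $v_i(h)>0$ for all $i$. For large $m$, the functions $f_1,\dots,f_d,uh^m$ have poles only along members of $\cE$. They are algebraically independent and $\dim Z=d+1$, so the sum of their polar divisors is big.
\end{proof}

By Theorem~\ref{thm:lefschetz} and a trace argument, $\gamma$ vanishes on a dense open subset of $X_{\bar\FF_p}$. It is therefore a combination of divisor classes. We may average these divisors over $G_{\FF_q}$, and correct them by $o$ and by pullbacks from $S$. We find that $c$ agrees with an element of $J(S)\otimes\QQ_\ell$ in $\H^1(S_{\bar\FF_p},V)$. Since $\H^1(\FF_q,\H^0(S_{\bar\FF_p},V))=0$ by weights, they agree in $\H^1(S,V)$.

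\subsection{The class is geometric}

We can now write
\[Nc=P_0+a_1P_1+\dots+a_rP_r,\]
where $N\ge1$ is an integer, $P_i\in J(S)$, and $1,a_1,\dots,a_r\in\QQ_\ell$ are linearly independent over $\QQ$. Shrink $S$ so that $J$ has constant $p$-rank. Specialization is then injective on all torsion points.

For $D\in\cD$, write $c_D=c(x_D)$. By linear independence, the points
\begin{equation}\label{eq:torsion}
Nj(x_D)-P_{0,D},\quad P_{1,D},\quad\dots,\quad P_{r,D}
\end{equation}
are torsion.

Fix $D_0\in\cD$, and let $m\ge1$ kill the points \eqref{eq:torsion} for $D_0$. Infinitely many members of $\cD$ meet $D_0$. Otherwise, a one-dimensional $C$ in the smooth locus of $D_0$ and disjoint from the other members would contradict abundance.

Let $D\ne D_0$ be such a member, and let $t$ be a generic point of $D\cap D_0$. Specialize $x_D$ and $x_{D_0}$ to geometric points of $X_t$. Both specializations have class $c_t$, so they coincide because $X_t$ is torsion-separated. Hence the points \eqref{eq:torsion} for $D$ and for $D_0$ have the same specializations, and $m$ kills them for $D$ too.

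These divisors $D$ are Zariski dense in $S$. It follows that $mP_i=0$ for $i\ge1$, and that $mP_0$ lies in the closed subset $mNj(X)\subset J$. If $mP_0=mNj(x)$ for a geometric point $x$ of the generic fibre, then $c=c(x)$. This proves Proposition~\ref{prop:ascent}. \qed

\section{Proof of the main theorem}\label{sect:proof}

Finite \'etale covers do not change the number of moduli. Call a curve \emph{deep} if it is geometrically of the form $(Y^{[\ell]})^{[\ell^n]}$, with $n$ given by Theorem~\ref{thm:torsion} for the genus of $Y$. A deep curve with $\mu\ge1$ is torsion-separated. If the generic fibre of a family is deep, so are all fibres over a dense open subset.

\begin{proposition}\label{prop:class}
Let $X$ be a deep curve over a finitely generated field $k$, with $\mu(X)\ge4$. The class of every Galois section of $X$ is geometric.
\end{proposition}

\begin{proof}
Spread $X$ out to a family of deep curves over an affine base $S$, such that the fibres of $S\to M_g$ have pure dimension $r=\trdeg k-\mu(X)$. Then $X_t$ is torsion-separated for every point $t$ of codimension $\le3$. Let $c\in\H^1(S,V)$ be the class of the section. We argue by induction on $r$.

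Suppose that $r=0$. The Hasse divisors are abundant by Proposition~\ref{prop:hasse}. By Proposition~\ref{prop:ascent}, it suffices to show that $c_H$ is geometric for each Hasse divisor $H$.

After shrinking $S$ around the generic point of $H$, we may assume that $H$ is smooth. We may also assume that there is an \'etale morphism $S_1\to S$ whose image contains $H$, with a simple local system $N_1$ such that $h(N_1)$ is the preimage of $H$.

Let $C\subset H$ be integral of dimension $1$, and choose $S_2$, $C'$, $N_2$ as in Proposition~\ref{prop:hasse}. Work on $S_1\times_SS_2$, near a point $b$ above $C'\cap h(N_2)$. There $h(N_1)$ is a smooth prime divisor, \'etale over $H$, which is not contained in $h(N_2)$. Let $W$ be a component of $h(N_1)\cap h(N_2)$ through $b$. By Proposition~\ref{prop:crossing}, $c_W$ is geometric. Moreover, $W$ meets a component of the preimage of $C$ without containing it.

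So the prime divisors of $H$ along which $c$ is geometric are abundant. Since $\dim H\ge3$, Proposition~\ref{prop:ascent} shows that $c_H$ is geometric.

Suppose that $r>0$. If $D\subset S$ is a prime divisor with $\mu(X_D)=\mu(X)$, then $c_D$ is geometric by Lemma~\ref{lem:spread} and induction. These divisors are abundant. Indeed, given $C$ and a closed point $b\in C$, choose a function which vanishes at $b$, but not identically on $C$ or on any component of the fibre of $S\to M_g$ through $b$. A component of its zero locus through $b$ is as required. We conclude by Proposition~\ref{prop:ascent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s$ be a Galois section. Its \emph{\'etale neighbourhoods} are the covers $Y\to X$ defined by the open subgroups containing $s(G_k)$. Each carries a section $s_Y$. The deep neighbourhoods are cofinal, because $(Y^{[\ell]})^{[\ell^n]}$ corresponds to a characteristic subgroup of $\pi_1(Y_{\bar k})$.

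Let $Y$ be a deep neighbourhood. By Proposition~\ref{prop:class} and Theorem~\ref{thm:torsion}, there is a unique $x_Y\in Y(\bar k)$ with $c(x_Y)=c(s_Y)$, and it lies in $Y(k^{\perf})$. If $\pi\colon Y'\to Y$ is a morphism of deep neighbourhoods, then $\pi_*\circ j=\deg(\pi)\cdot j\circ\pi$. By uniqueness, $\pi(x_{Y'})=x_Y$.

The points $x_Y$ thus define a $k^{\perf}$-point of the limit of the neighbourhoods. The fundamental group of this limit is $s(G_k)$. So the image $x\in X(k^{\perf})$ of this point has section $s$, which proves surjectivity.

If $x'\in X(k^{\perf})$ also has section $s$, then $x'$ lifts to a point of a deep neighbourhood $Y$ with section $s_Y$. That lift has class $c(s_Y)$, so it equals $x_Y$. Hence $x'=x$.
\end{proof}

\begin{thebibliography}{TamRNS}

\bibitem[AI]{AI} G. Anderson, R. Indik, \emph{On primes of degree one in function fields}, Proc. Amer. Math. Soc. 94 (1985).

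\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BdJ]{BdJ} B. Bhatt, A. J. de Jong, \emph{Lefschetz for local Picard groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[BS]{BS} B. Bhatt, P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem[Bre]{Bre} G. Bresciani, \emph{The section conjecture for the toric fundamental group over $p$-adic fields}, arXiv:2409.07923.

\bibitem[Bre24]{Bre24} G. Bresciani, \emph{On the birational section conjecture with strong birationality assumptions}, Invent. Math. 235 (2024).

\bibitem[Cor]{Cor} M. Cornalba, \emph{On the projectivity of the moduli spaces of curves}, J. Reine Angew. Math. 443 (1993).

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

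\bibitem[Gro]{Gro} A. Grothendieck, \emph{Brief an G. Faltings}, in Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. 242 (1997).

\bibitem[Hai]{Hai} R. Hain, \emph{Rational points of universal curves}, J. Amer. Math. Soc. 24 (2011).

\bibitem[HM]{HM} Y. Hoshi, S. Mochizuki, \emph{Topics surrounding the combinatorial anabelian geometry of hyperbolic curves IV: discreteness and sections}, Nagoya Math. J. (2024).

\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. 108 (1985).

\bibitem[Kee]{Kee} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem[KPR]{KPR} F.-V. Kuhlmann, M. Pank, P. Roquette, \emph{Immediate and purely wild extensions of valued fields}, Manuscripta Math. 55 (1986).

\bibitem[LL]{LL} Q. Liu, D. Lorenzini, \emph{Models of curves and finite covers}, Compositio Math. 118 (1999).

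\bibitem[LW]{LW} M. Luo, T. Watanabe, \emph{The section conjecture for generic pointed curves}, arXiv:2610.24986.

\bibitem[Nak]{Nak} H. Nakamura, \emph{Galois rigidity of pure sphere braid groups and profinite calculus}, J. Math. Sci. Univ. Tokyo 1 (1994).

\bibitem[OAI]{OAI} OpenAI, \emph{The $p$-adic section conjecture}, preprint (2026), github.com/openai/math.

\bibitem[PR]{PR} R. Pink, D. Roessler, \emph{On $\psi$-invariant subvarieties of semiabelian varieties and the Manin--Mumford conjecture}, J. Algebraic Geom. 13 (2004).

\bibitem[PSa]{PSa} F. Pop, M. Sa\"idi, \emph{On the specialization homomorphism of fundamental groups of curves in positive characteristic}, in Galois groups and fundamental groups, MSRI Publ. 41 (2003).

\bibitem[PSt]{PSt} F. Pop, J. Stix, \emph{Arithmetic in the fundamental group of a $p$-adic curve. On the $p$-adic section conjecture for curves}, J. Reine Angew. Math. 725 (2017).

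\bibitem[Ray82]{Ray82} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982).

\bibitem[Ray90]{Ray90} M. Raynaud, \emph{$p$-groupes et r\'eduction semi-stable des courbes}, in The Grothendieck Festschrift III, Progr. Math. 88 (1990).

\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland (1968).

\bibitem[ST]{ST} M. Sa\"idi, A. Tamagawa, \emph{Variation of fundamental groups of curves in positive characteristic}, J. Algebraic Geom. 26 (2017); arXiv:1510.06867.

\bibitem[Sti]{Sti} J. Stix, \emph{A monodromy criterion for extending curves}, Int. Math. Res. Not. (2005).

\bibitem[Tam04a]{TamFin} A. Tamagawa, \emph{Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups}, J. Algebraic Geom. 13 (2004).

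\bibitem[Tam04b]{TamRNS} A. Tamagawa, \emph{Resolution of nonsingularities of families of curves}, Publ. Res. Inst. Math. Sci. 40 (2004).

\bibitem[Wat]{Wat} T. Watanabe, \emph{Rational points of universal curves in positive characteristics}, Trans. Amer. Math. Soc. 372 (2019).

\end{thebibliography}

\end{document}
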